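\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{df}[thm]{Definition}
\newtheorem{thmi}{Theorem}
\numberwithin{equation}{subsection}

\newcommand{\op}[1]{\operatorname{#1}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\ch}{\op{ch}}
\newenvironment{pf}{\noindent{\bf Proof:}}{\hfill$\Box$\medskip}
\newcommand{\heading}[1]{\begin{center}\textit{#1}\end{center}}

\begin{document}

\title{K\"ahler homotopy types and Hilbert's tenth problem}
\author{Claude}
\date{Autonomous unpublished manuscript}
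\maketitle

\tableofcontents

\setcounter{section}{-1}

\section{Introduction}

The topology of a compact K\"ahler manifold is subject to strong
constraints, most of which come from Hodge theory. The cohomology
algebra carries a Hodge decomposition and satisfies the hard Lefschetz
theorem. The rational homotopy type is formal \cite{dgms}, and in the
simply connected case the homotopy groups carry mixed Hodge structures
\cite{mo}. For projective manifolds, L.~Katzarkov, T.~Pantev and
B.~To\"en \cite{kpt} combined these structures with C.~Simpson's
non-abelian Hodge theory \cite{si} into a Hodge decomposition of the
schematic homotopy type, and used it to exclude further homotopy types.
Behind all these results lies the \emph{realization problem}: which
homotopy types are those of compact K\"ahler manifolds? Each new
structure gives new necessary conditions, and one may hope that the list
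will eventually be complete, at least for simply connected spaces.

We show that this cannot happen. Closed simply connected manifolds of
dimension at least five can be classified algorithmically up to
diffeomorphism \cite{nw}, so the usual pathologies of group presentations
are absent. Nevertheless we have the following result.

\begin{thmi}\label{ti1}
No algorithm decides whether a closed simply connected smooth manifold is
homotopy equivalent to a compact K\"ahler manifold. The same is true for
homeomorphism, for diffeomorphism, and for isomorphism of integral
cohomology rings.
\end{thmi}

We now describe the results in more detail.

\heading{The recognition problem}

Theorem \ref{ti1} follows by applying the next statement to a set which
is recursively enumerable but not recursive.

\begin{thmi}\label{ti2}
Let $\cL$ be a non-empty recursively enumerable set of positive integers.
There exist a simply connected compact K\"ahler manifold $Z$ and a
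computable sequence $E_1,E_2,\dots$ of topological complex vector bundles
on $Z$, all of the same rank, such that the manifolds $M_k=\PP(E_k)$
satisfy the following conditions.
\begin{enumerate}
\item If $k\in\cL$, then $E_k$ is isomorphic to a sum of holomorphic line
bundles. In particular $M_k$ is diffeomorphic to a compact K\"ahler
manifold.
\item If $k\notin\cL$, then $H^*(M_k,\ZZ)$ is not the cohomology ring of
any compact K\"ahler manifold.
\item All the $M_k$ have the same rational homotopy type.
\end{enumerate}
\end{thmi}

By (3), every $M_k$ has the rational homotopy type of a K\"ahler manifold,
and hence also its schematization. So $M_k$ satisfies every restriction
which can be read on these invariants. By (1) and (2), the simply connected
manifolds which are not of K\"ahler homotopy type cannot be enumerated.
Therefore no enumerable list of computable obstructions detects all of
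them. It also follows that the existence of a holomorphic structure on a
topological vector bundle is undecidable, already over one fixed simply
connected K\"ahler manifold.

The method applies to rational homotopy types as well.

\begin{thmi}\label{ti3}
There is an algorithm which attaches to every non-constant polynomial $F$
with integer coefficients a closed simply connected manifold $M_F$, such
that the following conditions are equivalent.
\begin{enumerate}
\item $F$ has a rational zero.
\item $M_F$ has the rational homotopy type of a compact K\"ahler manifold.
\item $H^*(M_F,\QQ)$ is the cohomology algebra of a compact K\"ahler
manifold.
\end{enumerate}
\end{thmi}

A negative solution of Hilbert's tenth problem over $\QQ$ has been announced
in \cite{oai}. Granting it, the realization problem for rational homotopy
types is undecidable too. None of our theorems depends on \cite{oai}.

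\heading{Torus actions forced by the cohomology ring}

The main geometric ingredient is a new restriction on K\"ahler homotopy
types (Theorem \ref{tsplit}). The base is a product $Z=K\times B$, where
$B$ is a rational variety and $K$ is a blow-up of the Kummer manifold of a
non-algebraic torus. For suitable bundles $E$ on $Z$, let $X$ be
\emph{any} compact K\"ahler manifold with the rational cohomology algebra
of $\PP(E)$.

We show that the holomorphic two-forms of $X$ define a map
$X\to A/\pm1$, where $A$ is a torus. This torus has so few coherent sheaves
that the map is generically a fibre bundle, associated with an action of an
algebraic torus on its fibre. Localization at the fixed points then factors
the Chern polynomial of $E$, as if $E$ were a direct sum. Thus the K\"ahler
condition forces a system of polynomial equations to have a
\emph{rational} solution. With integral cohomology we also control the
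denominators of this solution.

\heading{Equations in line bundles}

The equations which arise are linear relations between unknown line bundles
in the $K$-theory of $\PP^1\times\PP^1$. Any Diophantine equation can be
put in this form. Given such a system, we construct a bundle $E$ without
knowing a solution, in such a way that every integral solution gives a
splitting of $E$ into holomorphic line bundles. Conversely, the
factorization attached to $X$ gives back a solution (Theorem \ref{tdict}).

\heading{Organization of the paper}

Section 1 introduces the tori and describes their reflexive sheaves.
Section 2 defines the manifolds $\PP(E)$ and constructs the map
$X\to A/\pm1$. Section 3 produces the torus action and proves the
splitting theorem. Section 4 encodes Diophantine equations and proves
Theorems \ref{ti2} and \ref{ti3}.

\heading{Related and future works}

The closest earlier work is that of C.~Voisin. She showed in \cite{v2}
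that a cohomology ring can force a torus to be non-algebraic, and used
Kummer manifolds to obtain simply connected examples. In \cite{v3} she
used projective bundles to force classes to be Hodge classes.
Section \ref{ss-hodge} follows these two papers, including a lemma of
P.~Deligne given in \cite{v2}. The use of the Bando--Siu theorem to
control sheaves on non-algebraic tori comes from Voisin \cite{v1} and
M.~Verbitsky \cite{ve}. Deducing local triviality of a fibration from
flatness of direct images is a familiar method, see for instance
\cite{cao}.

Hilbert's tenth problem has been used in simply connected homotopy theory
to prove that extension problems are undecidable \cite{ckmvw,man}. To
remove denominators we use a result of B.~Poonen \cite{po}, in the form
given by J.~Koenigsmann \cite{ko}.

We do not settle the analogous problem for smooth projective varieties.
The proof uses in an essential way that $A$ is not algebraic, and none of
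our manifolds has the homotopy type of a projective manifold. The
dimensions involved are very large, and we have not tried to reduce them.

\heading{Notations and conventions}

Cohomology has rational coefficients unless stated otherwise, and Hodge
classes are rational. A Zariski open set is the complement of a closed
analytic subset. We use mixed Hodge theory and the global invariant cycle
theorem \cite{de} for Zariski open subsets of compact K\"ahler manifolds,
where they hold with the same proofs (see \cite{fu}).

Let $\xi$ be a variable of cohomological degree two. For a monic
homogeneous polynomial $p(\xi)$ over a graded $\QQ$-algebra, $\ch(p)$
denotes the sum of the exponentials of its formal roots. The Chern
polynomial $p$ of a bundle $E$ on $Z$ is normalized so that
$\ch(p)=\ch(E)$ and $H^*(\PP(E))=H^*(Z)[\xi]/(p)$.

As input for an algorithm, a closed manifold is a compact Nash manifold
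defined over the real algebraic numbers. A triangulation and the
cohomology ring can be computed from such a description.

\section{A class of non-algebraic tori}

\subsection{Admissible tori}

Fix a quartic $g\in\QQ[x]$ without real roots, such that the Galois group
of $g(x^2)$ consists of all permutations of its eight roots which commute
with $\sigma\mapsto-\sigma$. This is the Galois group for the generic
quartic. So $g$ exists by Hilbert's irreducibility theorem, Hilbert sets
being dense in the real topology.

Let $\Sigma\subset\CC$ be the set of roots of $g(x^2)$. We have
$\bar\sigma\neq\pm\sigma$ for all $\sigma\in\Sigma$. A subset
$\Psi\subset\Sigma$ is a \emph{partial type} if $\Psi\cap-\Psi=\emptyset$,
and a \emph{type} if moreover it has four elements. The group
$\op{Aut}(\CC)$ acts transitively on the partial types of each cardinality.

\begin{df}
A complex torus $A$ of dimension $8$ is \emph{admissible} if there is a
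decomposition $H^1(A,\CC)=\bigoplus_{\sigma\in\Sigma}V_\sigma$ into planes
such that
\begin{enumerate}
\item $\gamma(V_\sigma)=V_{\gamma\sigma}$ for all $\gamma\in\op{Aut}(\CC)$;
\item $H^{1,0}(A)=V_\Phi$ for a type $\Phi$, where
$V_\Phi=\bigoplus_{\sigma\in\Phi}V_\sigma$.
\end{enumerate}
We write $\cN(A)=\op{NS}(A)\otimes\QQ$.
\end{df}

For example, let $T$ be a torus with $H^1(T)=\QQ[x]/(g(x^2))$, for which
$H^{1,0}(T)$ is the sum of the eigenlines of $x$ with eigenvalue in the
upper half plane. Then $A_0=T\times T$ is admissible.

\begin{lem}\label{ltorus}
Let $A$ be an admissible torus.
\begin{enumerate}
\item $\cN(A)\otimes\CC=\sum_\sigma V_\sigma\wedge V_{-\sigma}$.
\item Every proper irreducible analytic subset of $A$ is a point or a
translate of a subtorus of dimension $4$. In particular $H^k(A)\to H^k(U)$
is injective for $k\le7$, if $U\ne\emptyset$ is Zariski open.
\item A non-zero $a\in\cN(A)$, viewed as a hermitian form, has signature
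$(2,2)$ or $(4,4)$. In particular $a^4\ne0$. If $a_i\in\cN(A)$ and
$\sum a_i^2=0$, then all the $a_i$ vanish.
\item Let $\Delta\in H^4(A)$ be a Hodge class with
$\int\Delta\,\omega^6\ge0$ for all K\"ahler classes $\omega$. Then equality
holds for some K\"ahler class.
\end{enumerate}
\end{lem}
\begin{pf}
For a type $\Psi$, let $\delta_\Psi$ be the derivation of $H^*(A,\CC)$
acting by $1$ on $V_\Psi$ and by $-1$ on $V_{-\Psi}$. These derivations are
the $\op{Aut}(\CC)$-conjugates of $\delta_\Phi$. So they all kill the Hodge
classes and preserve the rational Hodge substructures. Hence Hodge classes
of degree two lie in $\sum V_\sigma\wedge V_{-\sigma}$, and those of degree
four lie in $\sum V_\sigma\wedge V_{-\sigma}\wedge V_\tau\wedge V_{-\tau}$.
The first of these spaces is rational and of type $(1,1)$, which proves (1).

The joint eigenspaces of the $\delta_\Psi$ on $H^1(A,\CC)$ are the
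$V_\sigma$. A rational Hodge substructure is therefore a sum of subspaces of
the $V_\sigma$, all of the same dimension. So subtori have dimension $0$,
$4$ or $8$. On a non-zero subquotient of $A$, a Hodge class of degree two
has no component of index $(\sigma,\bar\sigma)$, and cannot be positive.
Thus no such subquotient is an abelian variety. By
\cite[Theorem 10.9]{ue}, the quotient of an irreducible analytic subset of
$A$ by its connected stabilizer is projective. This quotient generates an
abelian variety, so it is a point. This proves (2).

Write the tangent space of $A$ as $\bigoplus_{\sigma\in\Phi}U_\sigma$, with
$U_\sigma$ dual to $V_\sigma$. The involution $\sigma'=-\bar\sigma$ of
$\Phi$ has no fixed point, so
$\Phi=\{\sigma_1,\sigma_1',\sigma_2,\sigma_2'\}$. The space $V_{-\sigma}$
consists of the antilinear forms on $U_{\sigma'}$. By (1), changing the
sign on $U_{\sigma_1'}\oplus U_{\sigma_2'}$ changes $a$ into $-a$. The
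kernel of $a$ is tangent to a subtorus, so the signature is as claimed.
Let $\omega_0$ be a K\"ahler form for which the $U_\sigma$ are orthogonal.
By (1) all classes in $\cN(A)$ are primitive for $\omega_0$, and the Hodge
index theorem completes (3).

For (4), letting $\omega$ degenerate shows that the constant form $\Delta$
is non-negative on every complex $2$-plane. Take the plane spanned by
$s_1u_1+u_1'$ and $s_2u_2+u_2'$, with $u_i\in U_{\sigma_i}$,
$u_i'\in U_{\sigma_i'}$ and $|s_i|=1$. The value of $\Delta$ on it is a
linear combination of the four monomials $s_1^{\pm1}s_2^{\pm1}$. It is
non-negative and has mean zero, so it vanishes. The coefficient of $s_1s_2$
is, up to a non-zero constant, $\Delta(u_1,u_2,\bar u_1',\bar u_2')$. Hence
the component of $\Delta$ in
$V_\sigma\wedge V_{-\sigma}\wedge V_\tau\wedge V_{-\tau}$ vanishes for
$(\sigma,\tau)=(\sigma_1,\sigma_2)$. By Galois conjugation it vanishes
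whenever $\tau\ne\pm\sigma$. The remaining components are orthogonal to
$\omega_0^6$.
\end{pf}

\subsection{Reflexive sheaves}

Let $A$ be admissible. Put $\Lambda=\pi_1(A)\subset\op{Lie}A$ and
$\TT=\op{Hom}(\op{NS}(A),\CC^\times)$. Line bundles representing a basis of
$\op{NS}(A)$ define a principal $\TT$-bundle on $A$. Together with the
universal cover, it gives a principal $\TT\times\Lambda$-bundle.

Call a $\TT\times\Lambda$-module \emph{special} if it is a finite direct
sum of modules of the following form. The torus $\TT$ acts by a character,
and $\lambda\in\Lambda$ acts by $\chi(\lambda)\exp\nu(\lambda)$. Here
$\chi$ is a unitary character and $\nu$ is an antilinear map from
$\op{Lie}A$ to a space of commuting nilpotent matrices. Call a holomorphic
bundle \emph{triangular} if it is an iterated extension of line bundles.

\begin{prop}\label{psheaf}
\begin{enumerate}
\item Taking associated bundles is a tensor equivalence from special
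modules to triangular bundles.
\item Every reflexive coherent sheaf on $A$ becomes a triangular bundle
after pull-back by the multiplication by some positive integer.
\end{enumerate}
\end{prop}
\begin{pf}
(1) A line bundle with $c_1\neq0$ has at least two negative eigenvalues, so
its $H^0$ and $H^1$ vanish \cite[Chapter 3]{bl}. It remains to treat
modules on which $\TT$ acts trivially, where the statement goes back to
\cite{mats}. If $\chi\ne1$, the associated bundle has no cohomology. If
$\chi=1$, its Dolbeault cohomology is computed by constant forms with the
differential given by $\nu$, as one sees by induction on the rank. So the
sections are the invariant vectors. Moreover every extension class is
represented by a constant $(0,1)$-form, and this form defines a special
module. Finally, every line bundle comes from a special module.

(2) Suppose first that the reflexive sheaf $F$ has no subsheaf of
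intermediate rank. Then $F$ is stable for every K\"ahler class $\omega$.
Let $\rho$ be its rank and $\Delta=2\rho c_2-(\rho-1)c_1^2$. By
\cite[Corollary 3]{bs} we have $\int\Delta\,\omega^6\ge0$, and equality
implies that $F$ is a projectively flat hermitian bundle. By Lemma
\ref{ltorus}(4), equality holds for some $\omega$. After pull-back by the
multiplication by $\rho$, the class $c_1(F)/\rho$ is integral. Then $F$ is a
line bundle tensored with a unitary flat bundle, hence a sum of line
bundles.

In general choose a saturated subsheaf $F'\neq F$ of maximal rank. By
induction and the first case, we may assume that $F'$ and
$F''=(F/F')^{\vee\vee}$ are triangular. Outside a proper analytic subset,
$F$ is an extension of $F''$ by $F'$. This subset has codimension at least
$4$, so removing it does not change $H^1$ of a vector bundle \cite{sch}.
The extension therefore extends to $A$, and it agrees with $F$ by
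reflexivity.
\end{pf}

\section{The Kummer fibration}

In this section we define a class of projective bundles, and show that any
compact K\"ahler manifold with the same cohomology algebra maps onto the
Kummer variety of an admissible torus.

\subsection{The manifolds $\PP(E)$}\label{ss-data}

Put $V=H^1(A_0)$ and $W=\bigwedge^2V$. Let $K_0$ be obtained by blowing up
the $2$-torsion points of $A_0$ and dividing by $\pm1$. It is a simply
connected compact K\"ahler manifold \cite{sp}, and its cohomology contains
the algebra $\bigwedge^{\op{ev}}V$.

Choose a non-zero class $t_0\in\cN(A_0)$ pulled back from the first factor
$T$. It has signature $(2,2)$. So on $K_0$ we have $t_0^4=\nu[T']$ with
$\nu>0$, where $T'$ is the image of a general fibre $\{\op{pt}\}\times T$.
Replacing $t_0$ by a multiple, we assume that $t_0$ is integral on $K_0$
and that $\nu$ is an integer. Let $K$ be the blow-up of $K_0$ along $\nu$
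disjoint submanifolds of the form $T'$. Let $t\in H^2(K,\ZZ)$ be the sum of
$t_0$ and of the $\nu$ new exceptional classes. Each of these is killed by
$t_0$ and has fourth power $-[T']$, so
\begin{equation}\label{et}
t^4=0.
\end{equation}
The space $H^2(K)$ is the direct sum of $W$ and of the span of all the
exceptional classes. We write $a^W$ for the component in $W$ of a class $a$.

Let $B_1$ be the blow-up of $(\PP^1)^n$ at the origin, with exceptional
divisor $P_0$. Let $B_2$ be the blow-up of $(\PP^1)^n$ at $s\ge1$ points,
with exceptional divisors $P_1,\dots,P_s$. Put $h_i=[P_i]$, so that
$H^*(P_i)=\QQ[h_i]/(h_i^n)$, and
\[
B=B_1\times B_2,\qquad R=H^*(B),\qquad Z=K\times B.
\]
The algebra $R$ is generated in degree two. Let $x,y\in H^2(B_1)$ be the
classes of the first two factors $\PP^1$, and let
$S=\PP^1\times\PP^1\times\{\op{pt}\}\subset B_1$ be disjoint from $P_0$. We
identify $I=\ZZ x\oplus\ZZ y\oplus\ZZ xy$ with the reduced integral
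cohomology of $S$. We have
\begin{equation}\label{eh}
h_0\,I=0,\qquad h_ih_k=0\quad(1\le i<k\le s).
\end{equation}

For $j=1,\dots,m$, suppose given
\begin{itemize}
\item Hodge classes $a_j\in H^2(K,\ZZ)$, such that the $a_j^W$ are pairwise
distinct and span $\cN(A_0)$;
\item integers $r_j\in\{1,3\}$ with $\sum r_ja_j=0$ and $r:=\sum r_j<n$;
\item classes $\tau_j$, each a sum of distinct classes among
$h_1,\dots,h_s$;
\item classes $w_j\in I\otimes\QQ$.
\end{itemize}
Note that $n>r\ge m\ge\dim\cN(A_0)=16$. Let $E$ be a topological complex
vector bundle of rank $r$ on $Z$ with
\begin{equation}\label{ech}
\ch(E)=\sum_{j=1}^m\exp(a_j+jh_0+\tau_j)\,(r_j+w_j).
\end{equation}
Let $p$ be its Chern polynomial, and $p_B\in R[\xi]$ the restriction of $p$
to $\{\op{pt}\}\times B$.

\emph{Until the end of Section 3, $X$ is a compact K\"ahler manifold
together with an isomorphism of graded algebras
$H^*(X)\simeq H^*(Z)[\xi]/(p)$.} We use it to view $H^*(K)$ and $R$ as
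subalgebras of $H^*(X)$.

\subsection{The Hodge decomposition of $X$}\label{ss-hodge}

\begin{prop}\label{phodge}
The classes $\xi$ and $a_j$, the exceptional classes of $K$, and all classes
in $H^2(B)$ are Hodge classes on $X$. The space $W$ is a Hodge substructure
of $H^2(X)$. There is a type $\Phi$ such that this Hodge structure is
induced by $V^{1,0}=V_\Phi$, $V^{0,1}=V_{-\Phi}$.
\end{prop}
\begin{pf}
Let $D$ be the derivation of $H^*(X,\CC)$ which multiplies $H^{i,k}$ by
$i-k$. As in \cite{v2}, we use that the connected group $\exp(\CC D)$
preserves each irreducible component of a subset defined by the ring
structure. A $D$-stable rational line in $H^2(X)$ consists of Hodge classes.

In degrees at most $4$, the algebra $H^*(X)$ agrees with
$H^*(K)\otimes H^*(B_1)\otimes H^*(B_2)\otimes\QQ[\xi]$. So a class of
degree two with square zero lies in one of the first three factors. It
involves no exceptional class, because all the centres have codimension at
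least three. These classes therefore form the union of the cone of
decomposable vectors in $W_\CC$ and of the $2n$ lines spanned by the classes
of the factors $\PP^1$. Hence $D$ kills the latter classes, and it preserves
$W_\CC$ and its cone. It follows that $D|_W$ is induced by an endomorphism
$\delta$ of $V_\CC$.

The span of the exceptional classes of $B_i$ is the annihilator in $H^2(X)$
of the classes of the factors $\PP^1$ of $B_i$. The span of the exceptional
classes of $K$ is the annihilator of $W^5=\bigwedge^{10}V$. So these three
spaces are $D$-stable. In each of them, distinct exceptional classes have
product zero and the squares are linearly independent. This forces $D$ to
be diagonal on them, hence zero.

The quotient $H^2(X)/H^2(Z)$ is a line, so $D\xi\in H^2(Z,\CC)$. Apply $D$
to the relation $p(\xi)=0$. We get a relation of degree less than $r$ in
$\xi$, whose coefficients must vanish. Since $c_1(E)\in H^2(B)$, the
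coefficient of $\xi^{r-1}$ gives $D\xi=0$. The other coefficients then give
$D\ch(E)=0$. Take the component of this identity in $H^2(K)\otimes R$, and
restrict the second factor to $P_0$. We obtain
\[
\sum_j r_j\,D(a_j)\otimes\exp(jh_0)=0 .
\]
As $m<n$, the classes $\exp(jh_0)$ are linearly independent. So $Da_j=0$.

Thus $D$ kills $\cN(A_0)$. This means that
$\delta v\wedge v'+v\wedge\delta v'=0$ for all $v\in V_\sigma$ and
$v'\in V_{-\sigma}$. Since $V_{-\sigma}$ is a plane, $\delta$ is a scalar
$\delta_\sigma$ on $V_\sigma$, and $\delta_{-\sigma}=-\delta_\sigma$. All
sums $\delta_\sigma+\delta_\tau$, including those with $\sigma=\tau$, lie
in $\{0,\pm2\}$. So either all the $\delta_\sigma$ are zero, or they are all
equal to $\pm1$. In the first case, for a non-zero $v\in V$, the space
$v\wedge V$ would consist of Hodge classes with vanishing products. This
contradicts the Hodge index theorem. In the second case take
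$\Phi=\{\sigma:\delta_\sigma=1\}$.
\end{pf}

\subsection{From two-forms to one-forms}

Fix a basis $v_1,\dots,v_8$ of $V_\Phi$ adapted to the $V_\sigma$. Let
$\omega_{kl}$ be the holomorphic two-form on $X$ with class $v_k\wedge v_l$.
An exact holomorphic form vanishes, so the $\omega_{kl}$ satisfy the
relations of $\bigwedge^{\op{ev}}V_\Phi$ at every point. The form
$\Omega=\omega_{12}\wedge\omega_{34}\wedge\omega_{56}\wedge\omega_{78}$ is
not identically zero. Let $X^\circ$ be the set where it does not vanish.

\begin{lem}\label{lforms}
There exist a connected \'etale double cover $X'\to X^\circ$, a smooth
K\"ahler compactification $X^\sharp$ of $X'$ over $X$, and holomorphic
one-forms $\alpha_1,\dots,\alpha_8$ on $X^\sharp$, such that
$\alpha_k\wedge\alpha_l=\omega_{kl}$. The involution of $X'$ changes the
sign of the $\alpha_k$.
\end{lem}
\begin{pf}
At a point of $X^\circ$ the algebra $\bigwedge^{\op{ev}}V_\Phi$ injects
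into the algebra of forms, because its top degree does. For fixed $k$, the
$\omega_{kl}$ span a $7$-dimensional space of decomposable two-forms. Such a
space has a common factor $\beta_k$. For distinct $i,j,k,l$ we have
$\omega_{ki}\wedge\omega_{lj}\ne0$, so $\beta_k$ and $\beta_l$ are not
proportional. Hence $\omega_{kl}=c_{kl}\beta_k\wedge\beta_l$ with
$c_{kl}=c_{lk}\ne0$, and the $\beta_k$ are independent since $\Omega\ne0$.
The relations give $c_{ij}c_{kl}=c_{ik}c_{jl}$ for distinct indices, and so
$c_{kl}=c_kc_l$ for suitable $c_k$. The forms $\alpha_k=c_k\beta_k$ satisfy
$\alpha_k\wedge\alpha_l=\omega_{kl}$, and this determines them up to a
common sign. They are therefore holomorphic forms on a double cover
$X'\to X^\circ$.

They are closed. Indeed $d\omega_{kl}=0$ gives
$d\alpha_k\wedge\alpha_k\wedge\alpha_l=0$ for all $l$. Hence
$d\alpha_k\wedge\alpha_k=0$, and locally
$d\alpha_k=\gamma_k\wedge\alpha_k$. Using $d\omega_{kl}=0$ again, we find
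$\gamma_k+\gamma_l\in\langle\alpha_k,\alpha_l\rangle$. So $\gamma_1$ lies in
$\langle\alpha_1,\alpha_2,\alpha_3\rangle\cap
\langle\alpha_1,\alpha_4,\alpha_5\rangle$ and $d\alpha_1=0$. The same
argument applies to each $\alpha_k$.

Extend $X'$ to a finite cover of $X$, and let $X^\sharp$ be a resolution of
this cover by blow-ups away from $X'$. Deligne's bigrading of $H^1(X',\CC)$
has three pieces $I^{1,0}=H^{1,0}(X^\sharp)$, $I^{0,1}$ and $I^{1,1}$. Let
$\alpha_k'$ be the component of $[\alpha_k]$ in $I^{1,0}$. The bigrading is
multiplicative and $[\omega_{kl}]\in I^{2,0}$, so
$[\omega_{kl}]=[\alpha_k'\wedge\alpha_l']$ in $H^2(X',\CC)$. As
$H^{2,0}(X^\sharp)$ injects into this group, the two forms are equal. By
uniqueness $\alpha'=\pm\alpha$, so the $\alpha_k$ extend to $X^\sharp$.
Finally $X'$ is connected, since otherwise $b_1(X)$ would be positive.
\end{pf}

\begin{lem}\label{lrat}
The $\alpha_k$ and their conjugates span a rational Hodge substructure of
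$H^1(X^\sharp)$, which is the first cohomology of an admissible torus.
\end{lem}
\begin{pf}
We claim that for each partial type $\Psi$ with $|\Psi|\ge2$ there is a
linear map $\alpha_\Psi:V_\Psi\to H^1(X^\sharp,\CC)$, unique up to sign,
such that $\alpha_\Psi(v)\alpha_\Psi(v')$ is the pull-back of
$v\wedge v'\in H^2(X,\CC)$. This statement is invariant under
$\op{Aut}(\CC)$, so we may assume that $\Psi\subset\Phi$. Existence is then
Lemma \ref{lforms}.

For uniqueness, suppose that another solution sends $v_k$ to
$\beta_k+\bar\eta_k$, where $\beta_k$ and $\eta_k$ are holomorphic forms.
At least four indices $k$ occur. The parts of type $(2,0)$ give
$\beta_k\wedge\beta_l=\alpha_k\wedge\alpha_l$, so after a change of sign
$\beta_k=\alpha_k$. The parts of type $(1,1)$ give
\begin{equation}\label{e11}
\alpha_k\bar\eta_l=\alpha_l\bar\eta_k\quad\text{in cohomology.}
\end{equation}
Recall that a holomorphic form $\theta$ vanishes if
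$[\theta\wedge\bar\theta]=0$. Multiplying \eqref{e11} by $\alpha_k$ gives
$\alpha_k\alpha_l\bar\eta_k=0$. Hence $\alpha_k\wedge\alpha_l\wedge\eta_k=0$
for all $l$, and so $\alpha_k\wedge\eta_k=0$. Multiplying \eqref{e11} by
$\bar\alpha_k\eta_l$ now gives $\alpha_k\wedge\eta_l=0$ for all $k$. Thus
$\eta_l=0$, which proves the claim.

By uniqueness, $V'_\sigma=\alpha_\Psi(V_\sigma)$ does not change when $\Psi$
is enlarged. Any two of the sets $\Psi$ containing $\sigma$ are joined by a
chain of inclusions of such sets, so $V'_\sigma$ depends only on $\sigma$.
We have $\gamma(V'_\sigma)=V'_{\gamma\sigma}$ for
$\gamma\in\op{Aut}(\CC)$. Hence $\sum V'_\sigma$ is defined over $\QQ$. It
has dimension at most $16$ and contains the $\alpha_k$ and the
$\bar\alpha_k$. So the sum is direct, and its part of type $(1,0)$ is
$\bigoplus_{\sigma\in\Phi}V'_\sigma$.
\end{pf}

\subsection{Construction of the fibration}

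\begin{prop}\label{pfib}
There exist an admissible torus $A$ and a surjective holomorphic map
$q:X\to A/\pm1$ with the following properties.
\begin{enumerate}
\item Let $Y$ be a general fibre, possibly disconnected. Restriction to $Y$
kills $H^{>0}(K)$, and identifies $R[\xi]/(p_B)$ with the monodromy
invariant part of $H^*(Y)$.
\item Let $a\in H^2(K)$ be a Hodge class on $X$ which vanishes on the
inverse image of a non-empty Zariski open set. Then $a^W=0$.
\end{enumerate}
\end{prop}
\begin{pf}
Lemma \ref{lrat} defines an admissible quotient $A$ of the Albanese torus of
$X^\sharp$. The map $X^\sharp\to A$ is surjective because $\Omega\ne0$.
After a translation it carries the involution of $X'$ to $-1$. So it
descends to a meromorphic map $q$ from $X$ to $A/\pm1$. The indeterminacy of
$q$ can be resolved by blow-ups. Since $A/\pm1$ contains no curve, the
fibres of these blow-ups are contracted, and $q$ is holomorphic.

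By the invariant cycle theorem, the image of $H^*(X)\to H^*(Y)$ is the
invariant part. It is a Hodge substructure compatible with the Lefschetz
decomposition, so the Poincar\'e pairing is non-degenerate on it. The form
$\Omega\wedge\bar\Omega$ is pulled back from a volume form on the base.
Hence $\int_Y\gamma$ is a fixed non-zero multiple of
$\int_X\Omega\,\bar\Omega\,\gamma$, for $\gamma\in H^*(X)$. The kernel of
the restriction is therefore the annihilator of $[\Omega\wedge\bar\Omega]$.
This class spans $H^{16}(K,\CC)$, and its annihilator is the ideal generated
by $H^{>0}(K)$. This proves (1).

In (2), the class $a$ is a combination of classes of divisors whose images
under $q$ have dimension at most $4$. The holomorphic forms in
$\bigwedge^6V_\Phi$ vanish on these divisors, as one checks on $X^\sharp$.
So they are killed by $a$, and hence by $a^W$. Since
$a^W\in V_\Phi\wedge V_{-\Phi}$ and $\dim V_\Phi=8$, we get $a^W=0$.
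\end{pf}

\section{Torus actions}

We now show that the fibre $Y$ carries an action of the torus $\TT$ attached
to $A$, and we study its fixed points.

\subsection{The action on the fibre}\label{ss-action}

Write a K\"ahler class of $X$ as $\omega_K+\kappa$, with
$\omega_K\in H^2(K,\RR)$ and $\kappa\in H^2(B,\RR)\oplus\RR\xi$. By
Proposition \ref{phodge} we may take $\kappa$ rational. By Proposition
\ref{pfib} it is ample on the general fibre, and its coefficient on $\xi$ is
non-zero. Choose line bundles $L_i$ on $X$, very ample and without higher
cohomology on the general fibre, whose classes form a basis of the Hodge
classes of degree two. We take $c_1(L_1)$ to be a multiple of $\kappa$.

Let $\varpi:A\to A/\pm1$ be the composite of the multiplication by a
positive integer with the quotient map. Its Galois group $\Gamma$ acts
trivially on $H^2(A)$. Let $f:\widehat X\to A$ be the base change of $q$,
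and put $F_i=(f_*L_i)^{\vee\vee}$. There is a $\Gamma$-stable Zariski open
set $U\ne\emptyset$, on which $\Gamma$ acts freely, such that
$\cX=f^{-1}(U)$ is smooth over $U$ and embeds in the fibre product of the
$\PP(F_i)$. After shrinking $U$, its image is cut out by the reflexive
subsheaf $\mathcal I\subset\bigotimes_i\op{Sym}^dF_i$ of its equations of
some large degree $d$.

By Proposition \ref{psheaf} we can choose $\varpi$ so that the $F_i$ are
associated with special modules, and $\mathcal I$ with a submodule.
Therefore $\TT\times\Lambda$ acts on the fibre $Y$ over a point $u\in U$ and
on the line bundles $L_i|_Y$. The space $\cX$, with the bundles $L_i$, is
the associated bundle over $U$.

For $\gamma\in\Gamma$, the canonical isomorphism $\gamma^*F_i\simeq F_i$
respects the decomposition by characters of $\TT$, because $\gamma$ acts
trivially on $\op{NS}(A)$. Transport along a path from $u$ to $\gamma u$,
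followed by this isomorphism, gives an element of $\prod\op{GL}(F_{i,u})$
which preserves $Y$ and commutes with $\TT$. Let $G$ be the Zariski closure
of the group generated by all these elements. It acts on cohomology through
the finite group $\pi_0(G)$, and it realizes the monodromy of $q$. We put
\[
H_\TT=H^*(B\TT)=\op{Sym}\cN(A),\qquad \cH=H^*_\TT(Y)^G .
\]
Since $Y$ is smooth and projective, $H^*_\TT(Y)$ is a free $H_\TT$-module
with reduction $H^*(Y)$. So $\cH$ is free, and
\begin{equation}\label{ered}
\cH/\cN(A)\cH=R[\xi]/(p_B).
\end{equation}
The equivariant Chern classes of the $L_i$ define a linear map
$z\mapsto\tilde z$ from the Hodge classes in $H^2(X)$ to $\cH$.

The Zariski closure of the image of $\Lambda$ is a commutative algebraic
group. A subgroup of finite index of $\Lambda$ maps to its identity
component, and there the homomorphism can be deformed to the trivial one.
Let $U'\to U$ be the corresponding finite cover, and $\cX'$ the pull-back of
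$\cX$. Topologically, $\cX'$ and the $L_i$ are associated with the
$\TT$-bundle alone. The Leray--Hirsch theorem then gives an injective ring
homomorphism
\begin{equation}\label{elh}
\cH\otimes_{H_\TT}\cU\longrightarrow H^*(\cX'),\qquad
\cU=H^{\op{ev}}(U'),
\end{equation}
which sends $\tilde z$ to the pull-back of $z$. By Lemma \ref{ltorus}(2),
$H^k(A)$ injects into $\cU$ for even $k\le6$.

A Hodge class $a\in H^2(K)$ vanishes on $Y$, so $\tilde a\in\cN(A)$. By
\eqref{elh} and Proposition \ref{pfib}(2),
\begin{equation}\label{einj}
\tilde a=0\ \Longrightarrow\ a^W=0 .
\end{equation}
In particular the classes $\tilde a_1,\dots,\tilde a_m$ are pairwise
distinct.

\subsection{The splitting theorem}

\begin{thm}\label{tsplit}
There exist monic homogeneous polynomials $p_j\in R[\xi]$, of degree $r_j$,
with the following properties.
\begin{enumerate}
\item The identity
\[
\sum_j\exp(\tilde a_j)\ch(p_j)=
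\sum_j\exp(\tilde a_j+jh_0+\tau_j)\,(r_j+w_j)
\]
holds in $H^*(A)\otimes R$ modulo $H^{\ge8}(A)\otimes R$.
\item For $1\le i\le s$, the polynomials $p_j$ and
$(\xi-jh_0-\tau_j)^{r_j}$ have the same restriction to $P_0\times P_i$.
\item Suppose that the isomorphism $H^*(X)\simeq H^*(\PP(E))$ comes from an
isomorphism of integral cohomology rings. If $r_j=1$, then $p_j=\xi-b_j$
with $b_j\in H^2(B,\ZZ[1/N_0])$. Here $N_0$ is a positive integer which
depends only on $a_1,\dots,a_m$.
\end{enumerate}
\end{thm}

We prove (1) and (2) here, and (3) in the next subsection. By the
localization theorem \cite{ab}, the restriction
\begin{equation}\label{eloc}
\cH\longrightarrow H^*(Y^\TT)^G\otimes H_\TT
\end{equation}
is injective, and becomes an isomorphism over the fraction field of $H_\TT$.
On a component of $Y^\TT$, a class $\tilde z$ restricts to $z$ plus an
element of $\cN(A)$, which we call its \emph{weight}. The weight is constant
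along each $G$-orbit of components.

\medskip\noindent
\emph{Step 1: the classes of $H^2(B)$ have weight zero.}
The coefficients of $p$ are polynomials in the $a_j$ over $R$. Let
$p'\in(\cU\otimes R)[\xi]$ be obtained by replacing $a_j$ by $\tilde a_j$.
Pull-back from $X$ and \eqref{elh} give a homomorphism
\begin{equation}\label{eiso}
(\cU\otimes R)[\xi]/(p')\longrightarrow\cH\otimes_{H_\TT}\cU .
\end{equation}
By \eqref{ered} it is a surjection between free $\cU$-modules of the same
rank, hence an isomorphism.

Let $z\in H^2(B)$. By \eqref{eloc}, the trace of multiplication by
$\tilde z^2$ on $\cH$ is a sum of the squares of the weights of $\tilde z$,
each with a positive multiplicity. By \eqref{eiso}, the image of this trace
in $\cU$ is zero, because $z$ is nilpotent in $R$. Lemma \ref{ltorus}(3)
shows that all the weights vanish.

\medskip\noindent
\emph{Step 2: factorization.}
By Step 1 and the injectivity of \eqref{eloc}, the classes $\tilde z$ with
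$z\in H^2(B)$ satisfy all the relations of $R$. So $\cH$ is an
$R\otimes H_\TT$-algebra. By \eqref{ered} and a count of ranks, it is free
with basis $1,\tilde\xi,\dots,\tilde\xi^{r-1}$. Thus
$\cH=(R\otimes H_\TT)[\xi]/(P)$, where $P$ is the characteristic polynomial
of $\tilde\xi$. By \eqref{eiso}, $P$ maps to $p'$.

For $a\in\cN(A)$, let $Y_a$ be the union of the fixed components on which
$\tilde\xi$ has weight $a$. After extension of scalars to the fraction field
of $H_\TT$, the $R$-module $H^*(Y_a)^G$ becomes a direct summand of a free
module. As $R$ is local, $H^*(Y_a)^G$ is free over $R$. Let $p_a\in R[\xi]$
be the characteristic polynomial of $\xi$ on it. We obtain
\[
P=\prod_ap_a(\xi-a),\qquad\text{and so}\qquad
\ch(p')=\sum_a\exp(a)\ch(p_a).
\]

\medskip\noindent
\emph{Step 3: identification of the factors.}
We have $\prod_ap_a=p_B$, and $p_B$ restricts on $P_0\times P_i$ to
$\prod_j(\xi-jh_0-\tau_j)^{r_j}$. Since $r<n$, this is a factorization in
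the polynomial ring $\QQ[h_0,h_i,\xi]$. So $p_a$ restricts to
$\prod_j(\xi-jh_0-\tau_j)^{n_{aj}}$ for some integers $n_{aj}\ge0$. Setting
$h_i=0$ shows that they do not depend on $i$.

Restrict the formula for $\ch(p')$ to $P_0$. The classes $\exp(jh_0)$ are
independent, so for each $j$
\[
\sum_an_{aj}\exp(a-\tilde a_j)=r_j\quad\text{in }\cU .
\]
In degree four this reads $\sum_an_{aj}(a-\tilde a_j)^2=0$. By Lemma
\ref{ltorus}(3), $n_{aj}=0$ unless $a=\tilde a_j$. The weights of
$\tilde\xi$ are therefore exactly the $\tilde a_j$, and the polynomials
$p_j=p_{\tilde a_j}$ satisfy (1) and (2). \hfill$\Box$

\subsection{Denominators}

We prove part (3) of Theorem \ref{tsplit}. Choose a linear form on $W$ which
takes distinct integer values $\nu_j$ on the $a_j^W$, and put
$N_0=\prod_{j<k}|\nu_j-\nu_k|$. By \eqref{einj} there is a linear form $\nu$
on $\cN(A)$ with $\nu(\tilde a_j)=\nu_j$.

Let $r_j=1$, and write $Y_j=Y_{\tilde a_j}$ and $p_j=\xi-b_j$. Then
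$H^*(Y_j)^G=R$. So $G$ permutes the components of $Y_j$ transitively, and
they have dimension $\dim B$, that is, codimension $r-1$ in $Y$. The
equivariant class $[Y_j]\in\cH$ is killed by $\tilde\xi-\tilde a_j-b_j$. For
degree reasons it follows that
\begin{equation}\label{ec}
[Y_j]=c\prod_{k\ne j}p_k(\tilde\xi-\tilde a_k),\qquad c\in\QQ .
\end{equation}

We first show that $c$ and $c\,b_j$ are integral. The weights of $L_1$ on
the sets $Y_{\tilde a_k}$ are distinct, so $Y_j$ is the common zero set of
all but one of the weight summands of $F_1$. These summands form a
$\Gamma$-stable subbundle. The base locus of the corresponding coherent
subsheaf of $f_*L_1$ is analytic in $\widehat X$. The components of its
image in $X$ which dominate $A/\pm1$ form a cycle which meets $Y$
transversally along $Y_j$. Thus the ordinary class of $Y_j$ is the
restriction of an integral class on $X$. By \eqref{ec} this class is
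\[
c\,\frac{p_B(\xi)}{\xi-b_j}
=c\,\xi^{r-1}+c\,\bigl(b_j-c_1(E)\bigr)\,\xi^{r-2}+\cdots .
\]
Hence $c\in\ZZ$ and $c\,b_j\in H^2(B,\ZZ)$.

It remains to show that $c$ divides a power of $N_0$. Let
$\chi_1,\dots,\chi_{r-1}$ be the characters of $\TT$ on the normal space at
a point $y_0\in Y_j$. Restricting \eqref{ec} to $y_0$ gives
\begin{equation}\label{ew}
\chi_1\cdots\chi_{r-1}=c\prod_{k\ne j}(\tilde a_j-\tilde a_k)^{r_k}.
\end{equation}
Apply the decomposition of \cite{bb} to the fixed locus of $\ker\chi_l$. It
gives a non-constant equivariant map $\PP^1\to Y$ sending $0$ to $y_0$,
where $\TT$ acts on $\PP^1$ through $\chi_l$. The point $\infty$ goes to
some $Y_{\tilde a_{k(l)}}$. The difference of the weights of a class at $0$
and at $\infty$ is its degree times $\chi_l$. So the classes of $H^2(B)$
have degree zero on this curve. Since $\kappa$ is ample, the degree $d_l$ of
$\xi$ is a non-zero integer, and
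$d_l\chi_l=\tilde a_j-\tilde a_{k(l)}$. Applying $\nu$ to \eqref{ew} yields
\[
\prod_l(\nu_j-\nu_{k(l)})=c\,\prod_ld_l\,\prod_{k\ne j}(\nu_j-\nu_k)^{r_k}.
\]
Hence $c$ divides $N_0^{r-1}$. \hfill$\Box$

\section{Restrictions on homotopy types}

In this section we translate Diophantine equations into realization
problems, and prove the theorems of the introduction.

\subsection{Equations in line bundles}

Write $(\alpha,\beta,\gamma)$ for $\alpha x+\beta y+\gamma xy$, and put
\[
\ell(u,v)=\exp(ux+vy)-1=(u,v,uv).
\]
An integer matrix $\mu=(\mu_{iz})$ and a vector $c=(c_i)$ with entries in
$I$ define a \emph{system} $(\mu,c)$ of equations
\[
\sum_z\mu_{iz}\,\ell(u_z,v_z)=c_i
\]
in the unknowns $(u_z,v_z)$. For positive integers $k,k'$, let $\psi_{k,k'}$
be the substitution $x\mapsto kx$, $y\mapsto k'y$, and put
$\psi_k=\psi_{k,k}$. The map $(u,v)\mapsto(ku,k'v)$ is a bijection from the
complex solutions of $(\mu,c)$ to those of $(\mu,\psi_{k,k'}c)$.

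\begin{lem}\label{lcode}
Consider finitely many polynomial equations over $\ZZ$ in variables
$\theta_1,\dots,\theta_b$, depending polynomially on integer parameters. One
can construct a system $(\mu,c)$, with $\mu$ independent of the parameters,
such that over every subring of $\CC$ the solutions $\theta$ are exactly the
tuples $(v_1,\dots,v_b)$ which occur in solutions of $(\mu,c)$.

One can further add an unknown $(u_*,v_*)$ subject to $v_*=\theta_1$ and
$u_*v_*=1$. Every integral solution $\theta$ with $\theta_1\ne0$ then gives
a solution of the enlarged system with all $v_z\in\ZZ$ and all
$u_z\in\theta_1^{-1}\ZZ$.
\end{lem}
\begin{pf}
For integers $\alpha$ and $\eta$, the equation
$\ell(u,v)+\ell(u',v')=(\alpha,2\eta,\alpha\eta)$ determines $(u',v')$ and
imposes $(2u-\alpha)(v-\eta)=0$. Using it for $\alpha=0$ and for $\alpha=1$
imposes exactly $v=\eta$. By symmetry we can impose $u=\eta$. So we may use
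auxiliary unknowns of the forms $\ell(\zeta,0)$, $\ell(\zeta,1)$,
$\ell(0,\zeta)$ and $\ell(1,\zeta)$. For integers $n_z$ and $\gamma$, the
equations
\begin{align*}
\textstyle\sum n_z\ell(u_z,v_z)+\ell(\zeta,0)+\ell(\zeta',1)
&=(0,\gamma+1,0),\\
\textstyle\sum n_z\ell(u_z,v_z)+\ell(\zeta,0)+\ell(0,\zeta')
&=(0,0,\gamma)
\end{align*}
determine $\zeta$ and $\zeta'$. They impose respectively
$\sum n_zv_z=\gamma$ and $\sum n_zu_zv_z=\gamma$. By symmetry we can impose
$\sum n_zu_z=\gamma$. In each case $\gamma$ appears only on the right-hand
side.

By adding variables, reduce the given equations to linear equations,
equations $\theta\theta'=\theta''$, and equations setting a variable equal
to a parameter. Represent each variable $\theta$ by an unknown
$(1,\theta)$. To express $\theta\theta'=\theta''$, take unknowns $(u,1)$ and
$(u',v')$, and impose
\[
u\cdot1=1\cdot\theta,\qquad u'=u,\qquad v'=\theta',\qquad
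u'v'=1\cdot\theta'' .
\]
This proves the first assertion. The unknown $(u_*,v_*)$ enters only through
the two displayed types of equation. There the denominator of $u_*$ affects
only the auxiliary unknown $\ell(\zeta,0)$ and the first coordinates of the
two unknowns attached to it. This proves the second assertion.
\end{pf}

\subsection{Two lemmas}

The relations which Theorem \ref{tsplit} detects involve four moments at a
time. The first lemma shows that this is enough to express any linear
system.

\begin{lem}\label{lmom}
Let $\mu$ be a non-zero integer matrix with columns indexed by a set $J^*$.
There exist a finite set $J_0\supset J^*$, subsets $J_1,\dots,J_s$ of $J_0$
and distinct integers $\lambda_j$, $j\in J_0$, such that the equations
\begin{equation}\label{emom}
\sum_{j\in J_i}\lambda_j^k\,\delta_j=0\qquad(0\le k\le3)
\end{equation}
have the following properties.
\begin{enumerate}
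\item The equations for $1\le i\le s$ imply $\mu(\delta|_{J^*})=0$.
\item Every rational vector in $\ker\mu$ extends to a rational solution of
the equations for $0\le i\le s$.
\end{enumerate}
\end{lem}
\begin{pf}
It suffices to find rational $\lambda_j$. Start with distinct values on
$J^*$. Let $J_i$ consist of some old indices and of three new ones. The four
equations \eqref{emom} determine the three new $\delta_j$, and impose the
single condition $\sum_{j\text{ old}}\varphi(\lambda_j)\delta_j=0$. Here
$\varphi$ is the monic cubic vanishing at the new $\lambda_j$. If there are
two old indices $j,j'$, the ratio $\varphi(\lambda_j)/\varphi(\lambda_{j'})$
can be given any non-zero rational value. Indeed
$\lambda\mapsto(\lambda_j-\lambda)/(\lambda_{j'}-\lambda)$ is a M\"obius
transformation, and any non-zero rational number is a product of three
distinct ones avoiding a given finite set.

For each non-zero row $(\mu_z)$ of $\mu$, introduce a new index $z'$ for
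every $z$ with $\mu_z\ne0$. Use one set as above to impose a condition
$\sum\varphi(\lambda_{z'})\delta_{z'}=0$. Then use one set for each $z$ to
impose $\varphi(\lambda_{z'})\delta_{z'}=\mu_z\delta_z$. Finally add four
indices which belong only to $J_0$. Their $\delta_j$ can always be chosen so
as to solve the equations for $i=0$.
\end{pf}

The rank of our bundles is smaller than the dimension of $Z$, so they need
not be determined by their Chern classes. The second lemma removes this
ambiguity. Put
\[
\bar Z=K\times(S\vee\PP^n)\times B_2,\qquad \bar Z_0=K\times\PP^n\times B_2 .
\]
The manifold $B_1$ is a connected sum of $(\PP^1)^n$ and
$\overline{\PP}{}^n$. Pinching the neck and projecting $(\PP^1)^n$ to $S$
gives a map $\pi:Z\to\bar Z$. The classes $a_j$, $h_i$, $x$, $y$ all come
from $\bar Z$. The $d$-th power map on both factors of $S$ defines a
self-map $\psi_d$ of $\bar Z$. It is the identity on the retract $\bar Z_0$,
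and it multiplies $x$ and $y$ by $d$.

\begin{lem}\label{ltop}
Let $E_0$ be a bundle of rank $r$ on $\bar Z_0$. One can compute an integer
$d>0$ with the following properties.
\begin{enumerate}
\item If $\gamma_i\in H^{2i}(\bar Z,\ZZ)$ extends $c_i(E_0)$ for
$1\le i\le r$, then $E_0$ extends to a bundle on $\bar Z$ with Chern classes
$\psi_d^*\gamma_i$.
\item Two extensions of $E_0$ to $\bar Z$ with the same rational Chern
classes become isomorphic after pull-back by $\psi_d$.
\end{enumerate}
\end{lem}
\begin{pf}
The fibre of the map $BU(r)\to\prod_{i\le r}K(\ZZ,2i)$ given by the Chern
classes has finite homotopy groups, which are computable \cite{br}. Part (1)
asks for a lift of a map along this fibration, relative to $\bar Z_0$. Part
(2) asks for a lift of a homotopy, once the torsion difference of the Chern
classes has been killed. In both cases there are finitely many successive
obstructions. They lie in groups $H^*(\bar Z,\bar Z_0;C)$ with $C$ finite,
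or in the torsion of $H^*(\bar Z,\bar Z_0;\ZZ)$. By the K\"unneth formula
these groups are sums of two parts, on which $\psi_k$ acts by $k$ and by
$k^2$. So each obstruction is killed by a $\psi_k$, with $k$ independent of
the obstruction. Take for $d$ the product of these integers.
\end{pf}

\subsection{The manifold attached to a system}

\begin{thm}\label{tdict}
Let $\mu$ be a non-zero integer matrix. One can compute a simply connected
compact K\"ahler manifold $Z$, positive integers $r$ and $N$, and, for every
$c$ such that $(\mu,c)$ has a complex solution, a topological bundle $E_c$
of rank $r$ on $Z$. The manifolds $M(c)=\PP(E_c)$ have the following
properties.
\begin{enumerate}
\item If $(\mu,c)$ has an integral solution, then $E_c$ is isomorphic to a
sum of holomorphic line bundles.
\item If $H^*(M(c),\QQ)$ is the cohomology algebra of a compact K\"ahler
manifold, then $(\mu,c)$ has a solution in $\QQ$.
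\item If $H^*(M(c),\ZZ)$ is the cohomology ring of a compact K\"ahler
manifold, then $(\mu,c)$ has a solution in $\ZZ[1/N]$.
\item $M(c)$ and $M(\psi_{k,k'}c)$ have the same rational homotopy type.
\end{enumerate}
\end{thm}
\begin{pf}
\emph{The data.} Apply Lemma \ref{lmom}. For $j\in J_0$ put
\[
a_j=\lambda_jt,\qquad \tau_j=\sum_{i\ge1,\ j\in J_i}h_i ,
\]
and put $r_j=1$ if $j\in J^*$, $r_j=3$ otherwise. Add finitely many indices
with $r_j=1$ and $\tau_j=0$. Choose their classes $a_j$ so that the $a_j^W$
are distinct and span $\cN(A_0)$, and so that $\sum r_ja_j=0$. Number all
the indices from $1$ to $m$, and take $n=r+1$. This gives data as in Section
\ref{ss-data}. Let $E_0$ be the sum over $j$ of $r_j$ copies of the line
bundle on $\bar Z_0$ with class $a_j+jh_0+\tau_j$.

For $w=(w_j)$, let $\mathcal C(w)$ be the right-hand side of \eqref{ech},
viewed on $\bar Z$. If $\delta=(\delta_j)$ is supported on $J_0$, the
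relations \eqref{eh} give
\begin{align*}
\mathcal C(w+\delta)-\mathcal C(w)=\ &\sum_{j\in J_0}\exp(\lambda_jt)\,\delta_j\\
&+\sum_{i=1}^s(\exp h_i-1)\sum_{j\in J_i}\exp(\lambda_jt)\,\delta_j .
\end{align*}
Since $t^4=0$, this vanishes when $\delta$ satisfies \eqref{emom} for
$0\le i\le s$.

Fix a rational matrix $\mu'$ with $\mu\mu'\mu=\mu$. Define $w(c)$ to be
$\mu'c$ on $J^*$ and zero elsewhere. Let $(u_z,v_z)$ be a complex solution
of $(\mu,c)$. Then $\delta_z=\ell(u_z,v_z)-w(c)_z$ is killed by $\mu$.
Extend it to a solution $\delta$ of \eqref{emom}, by a rational linear map
chosen once and for all. Put $w'=w(c)+\delta$, so that
$\mathcal C(w')=\mathcal C(w(c))$. Each $r_j+w'_j$ is a sum of $r_j$
exponentials. This is clear when $r_j=1$, and for $r_j=3$ it follows from
\[
3+(\alpha,\beta,\gamma)=\exp(\gamma x+y)+\exp((\alpha-\gamma)x)
+\exp((\beta-1)y).
\]
So $\mathcal C(w(c))$ is a sum of $r$ exponentials. In particular the Chern
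classes $c_i$ which it determines vanish for $i>r$.

\medskip\noindent
\emph{The bundle.} Let $d_1$ be a common denominator for $\mu'$, for the
extension map, and for their composite. Then $\psi_{d_1}w(c)$ is integral,
so $\psi_{d_1}^*\mathcal C(w(c))$ is the Chern character of a virtual bundle
extending $E_0$. By Lemma \ref{ltop}(1), $E_0$ extends to a bundle $\bar E$
of rank $r$ with Chern character $\psi_{d_1d}^*\mathcal C(w(c))$. We put
\[
E_c=\pi^*\psi_d^*\bar E .
\]
It satisfies \eqref{ech} with $w=w(\psi_ec)$, where $e=d_1d^2$.

The construction is effective. One finds $\bar E$ by searching through the
simplicial maps from subdivisions of $\bar Z$ to a Grassmannian which extend
a classifying map of $E_0$, and computing their Chern classes. Polynomial
approximation of a classifying map of $E_c$ then gives a Nash description of
$M(c)$.

\medskip\noindent
\emph{Proof of (1).} For an integral solution, $\psi_{d_1}w'$ is integral.
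The decomposition into exponentials gives a sum of line bundles on $\bar Z$
which extends $E_0$ and has the same Chern character as $\bar E$. By Lemma
\ref{ltop}(2), $E_c$ is isomorphic to a sum of line bundles. Their classes
are combinations of the $a_j$, the $h_i$, $x$ and $y$. These are Hodge
classes on $Z$, so the line bundles have holomorphic structures.

\medskip\noindent
\emph{Proof of (2) and (3).} Apply Theorem \ref{tsplit}, with
$w=w(\psi_ec)$. Define $w''_j\in I\otimes\QQ$ by
$\ch(p_j)|_S=r_j+w''_j$. Fix $i\ge1$, and restrict to $S\times P_i$.

By Theorem \ref{tsplit}(2), the lower coefficients of $p_j(\xi+\tau_j)$
lie in the ideal generated by $I$. They have degree at most $3$ in $h_i$,
and $I^3=0$. Hence $\ch(p_j)$ is $\exp(\tau_j)$ times a polynomial in $h_i$
of degree at most $6$, with constant term $r_j+w''_j$. Here $\tau_j$
restricts to $h_i$ if $j\in J_i$, and to zero otherwise. So Theorem
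\ref{tsplit}(1) takes the form
\[
Q_0(h_i)+\exp(h_i)\,Q_1(h_i)\equiv0\pmod{h_i^n},
\]
where $Q_0,Q_1$ are polynomials of degree at most $6$ with coefficients in
$(H^*(A)/H^{\ge8}(A))\otimes H^*(S)$. As a power series in $h_i$, the
left-hand side satisfies a linear differential equation of order $14$ with
constant coefficients. Since $n\ge14$ it is zero, and so $Q_1=0$. The
constant term of $Q_1$ gives
\[
\sum_{j\in J_i}\exp(\lambda_j\tilde t\,)\,(w''_j-w_j)\equiv0
\pmod{H^{\ge8}(A)}.
\]
By \eqref{einj} we have $\tilde t\ne0$, and so $\tilde t^{\,3}\ne0$ by Lemma
\ref{ltorus}(3). Thus $w''-w$ satisfies \eqref{emom} for $1\le i\le s$.
Lemma \ref{lmom} gives
\[
\mu(w''|_{J^*})=\mu(w|_{J^*})=\psi_ec .
\]
For $z\in J^*$ we have $p_z=\xi-b_z$. Write $b_z|_S=u_zx+v_zy$, so that
$w''_z=\ell(u_z,v_z)$. Then $(u_z/e,v_z/e)$ is a rational solution of
$(\mu,c)$. In the situation of (3), Theorem \ref{tsplit}(3) shows that it
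lies in $\ZZ[1/N]$, with $N=eN_0$.

\medskip\noindent
\emph{Proof of (4).} The substitution $\psi_{k,k'}$ extends to an
automorphism of $H^*(Z)$ fixing the $a_j$ and the $h_i$: divide the class of
the third factor $\PP^1$ of $B_1$ by $kk'$. So the two manifolds have
isomorphic cohomology algebras. They are simply connected, and they are
formal. Indeed $Z$ is formal \cite{dgms}, so $\PP(E_c)$ has a model obtained
from $H^*(Z)[\xi]$ by adjoining one odd generator with differential $p$.
Since $p$ is monic, this model is quasi-isomorphic to $H^*(Z)[\xi]/(p)$.
\end{pf}

\subsection{Undecidability}

\noindent{\bf Proof of Theorem \ref{ti3}:}
Let $(\mu,c)$ be the system attached to $F=0$ by the first part of Lemma
\ref{lcode}. It has a complex solution, since $F$ is not constant. Put
$M_F=M(c)$. If $F$ has a rational zero, then $(\mu,\psi_kc)$ has an integral
solution for some $k$. By parts (1) and (4) of Theorem \ref{tdict}, $M_F$
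has the rational homotopy type of the K\"ahler manifold $M(\psi_kc)$. The
second condition of the theorem clearly implies the third, and the third
implies the first by Theorem \ref{tdict}(2). \hfill$\Box$

\medskip

To pass from $\ZZ[1/N]$ to $\ZZ$ we use the following fact
\cite[Proposition 6]{ko}. Let $\alpha,\beta$ be non-zero integers such that
the quaternion algebra $(\alpha,\beta)$ over $\QQ$ splits over $\RR$. Put
\[
S_{\alpha,\beta}=\{2x_1:\ x_1^2-\alpha x_2^2-\beta x_3^2+\alpha\beta x_4^2=1,
\ x_i\in\QQ\}.
\]
Then $S_{\alpha,\beta}+S_{\alpha,\beta}$ is the ring of rational numbers
which are integral at all the primes where $(\alpha,\beta)$ ramifies.

\medskip

\noindent{\bf Proof of Theorem \ref{ti2}:}
Let $q(N,k)$ be the $k$-th prime larger than $N$. Recursively enumerable
sets are Diophantine, by the theorem of Davis, Putnam, Robinson and
Matiyasevich \cite{mat}. So there is a polynomial
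$F(N,\theta_1,\dots,\theta_b)$ such that, for each $N\ge1$, the values of
$\theta_1$ at its integral zeros are exactly the primes $q(N,k)$ with
$k\in\cL$.

Add equations stating that each $\theta_i$ lies in
$S_{\alpha,\beta}+S_{\alpha,\beta}$. Write the rational witnesses as
fractions whose denominator is one plus a sum of four squares, and clear
denominators. We obtain polynomial equations with parameters
$N,\alpha,\beta$. Let $(\mu,c)$ be the system attached to them by Lemma
\ref{lcode}, including the unknown $(u_*,v_*)$.

The matrix $\mu$ does not depend on the parameters. We can therefore take
for $N$ the integer attached to $\mu$ by Theorem \ref{tdict}. Choose
$(\alpha,\beta)$ split over $\RR$ and ramified at all the primes dividing
$N$. Then
\begin{equation}\label{eint}
(S_{\alpha,\beta}+S_{\alpha,\beta})\cap\ZZ[1/N]=\ZZ .
\end{equation}
Since $\cL$ is not empty, $(\mu,c)$ has a rational solution. Put
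\[
q_k=q(N,k),\qquad c^{(k)}=\psi_{q_k,1}c,\qquad E_k=E_{c^{(k)}} .
\]
By Theorem \ref{tdict}(4), all the manifolds $M_k=\PP(E_k)$ have the same
rational homotopy type.

Let $k\in\cL$. Our equations have an integral solution with $\theta_1=q_k$.
By Lemma \ref{lcode}, the system $(\mu,c)$ has a solution with all
$v_z\in\ZZ$ and all $u_z\in q_k^{-1}\ZZ$. So $(\mu,c^{(k)})$ has an integral
solution, and Theorem \ref{tdict}(1) applies.

Conversely, suppose that $H^*(M_k,\ZZ)$ is the cohomology ring of a compact
K\"ahler manifold. By Theorem \ref{tdict}(3), the system $(\mu,c)$ has a
solution with all $v_z$ and all $q_ku_z$ in $\ZZ[1/N]$. By \eqref{eint} the
corresponding $\theta_1,\dots,\theta_b$ are integers. Hence
$\theta_1=q_{k'}$ for some $k'\in\cL$. Moreover $q_ku_*=q_k/q_{k'}$ lies in
$\ZZ[1/N]$. As the prime $q_{k'}$ does not divide $N$, we conclude that
$k=k'\in\cL$. \hfill$\Box$

\end{document}
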